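\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\cA{{\mathcal A}}
\def\cN{{\mathcal N}}
\def\cV{{\mathcal V}}
\def\cR{{\mathcal R}}
\def\cE{{\mathcal E}}
\def\cL{{\mathcal L}}
\def\Hr{H^1_{\mathrm{rad}}}

\begin{document}

\title[Nonlinear estimates of Ozawa--Tsutsumi type]{On sharp estimates of Ozawa--Tsutsumi type for the radial mass-critical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how the Ozawa--Tsutsumi and Strichartz norms of radial solutions of the mass-critical nonlinear Schr\"odinger equation in dimension $d \geq 3$ depend on the mass $M$. These norms were known to be finite by compactness arguments which give no rate. In the defocusing case we show that they grow at most polynomially; the scattering size, for instance, is $O(M^{d/(d-2)})$ for large $M$. In the focusing case we show that their suprema blow up at the ground state $Q$ exactly like $(\|Q\|_2^2 - M)^{-1/2}$, and we find the optimal constant. Both results come from one monotone quantity, defined by a bounded function of the generator of dilations, which requires no regularity beyond $L^2$.
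\end{abstract}

\section{Introduction}

For $d \geq 3$, let $u$ solve the mass-critical Schr\"odinger equation
\begin{equation} \label{e:NLS}
i\partial_t u + \Delta u = \mu |u|^{\frac4d} u, \qquad u(0) = u_0 \in L^2(\R^d).
\end{equation}
The equation is defocusing if $\mu = 1$ and focusing if $\mu = -1$, and it conserves the mass $M(u) = \|u\|_2^2$. When $\mu = 0$, Ozawa and Tsutsumi \cite{OT} proved the sharp estimate
\begin{equation} \label{e:OT}
\|(-\Delta)^{\frac{2-d}{4}}(u\overline{v})\|_{L^2(\R^{1+d})}^2 \leq \frac{2^{-d}\pi^{\frac{2-d}{2}}}{\Gamma(\frac d2)} \|u_0\|_2^2 \|v_0\|_2^2
\end{equation}
for pairs of solutions. Bennett, Bez, Jeavons and Pattakos \cite{BBJP} placed \eqref{e:OT} in a one-parameter family of sharp inequalities which also contains estimates of Carneiro \cite{Carneiro} and of Planchon and Vega \cite{PV}. The Planchon--Vega estimate comes from a virial identity and persists, in a suitable form, under a defocusing nonlinearity, but it requires derivatives of the data. Estimate \eqref{e:OT} is the one member of the family which involves only the mass. We ask what happens to it, and to its constant, when $\mu \neq 0$.

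This is a quantitative form of the scattering problem for \eqref{e:NLS}. Throughout, we write
\[
p = 2 + \tfrac4d, \qquad q = \tfrac{2d}{d-2},
\]
and $Q$ denotes the ground state, the positive radial $H^1$ solution of $-\Delta Q + Q = Q^{p-1}$, with mass $M_Q$. It is known that the scattering size $\|u\|_{L^p(\R^{1+d})}^p$ is bounded by a finite function of the mass, for all masses if $\mu = 1$ and for masses below $M_Q$ if $\mu = -1$. For radial data this is due to Tao, Visan and Zhang \cite{TVZ} and to Killip, Visan and Zhang \cite{KVZ}, and for general data to Dodson \cite{D1,D2}. These proofs rule out a minimal counterexample and do not say how large the function is. Its behaviour as $M \to 0$ is governed by the sharp linear constant and was studied by Duyckaerts, Merle and Roudenko \cite{DMR}. We are not aware of any earlier explicit upper bound for large mass, or near $M_Q$, even for radial data.

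Our first result is a polynomial bound. Here and below, $c$ and $C$ denote positive constants depending only on $d$.

\begin{theorem} \label{t:defocusing}
Let $d \geq 3$ and $\mu = 1$, and let $u_0 \in L^2(\R^d)$ be radial with mass $M$. Then $u$ is global and
\begin{equation} \label{e:poly}
\|u\|_{L^p_{t,x}}^p + \|u\|_{L^2_tL^q_x}^2 + \big\| |x|^{-1}u \big\|_{L^2_{t,x}}^2 \leq C M (1+M)^{\frac{2}{d-2}}.
\end{equation}
If $v$ is any other solution, radial or not, then
\begin{equation} \label{e:NLOT}
\|(-\Delta)^{\frac{2-d}{4}}(u\overline{v})\|_{L^2_{t,x}}^2 \leq C(1+M)^{\frac{2}{d-2}} \|u_0\|_2^2\|v_0\|_2^2.
\end{equation}
For every $M \geq 1$ there is a radial solution of mass $M$ with $\|u\|_{L^p_{t,x}}^p \geq cM^{\frac{d+1}{d}}$.
\end{theorem}

Thus the largest scattering size at large mass lies between constant multiples of $M^{\frac{d+1}{d}}$ and $M^{\frac{d}{d-2}}$. For comparison, Tao's quantitative bound \cite{Tao} for the radial energy-critical equation is exponential in a power of the energy.

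In the focusing case we obtain both the exact rate and the optimal constant. Let $J$ be any one of the four functionals
\begin{equation} \label{e:J}
\|(-\Delta)^{\frac{2-d}{4}}(|f|^2)\|_2^2, \qquad \|f\|_p^p, \qquad \|f\|_q^2, \qquad \big\||x|^{-1}f\big\|_2^2.
\end{equation}
Their time integrals give, in order, the Ozawa--Tsutsumi, Strichartz, endpoint Strichartz and Kato smoothing norms. Let $\mathbf{I}_J(M)$ be the supremum of $\int J(u(t))\,\mathrm{d}t$ over all radial solutions of mass $M$ of the focusing equation.

\begin{theorem} \label{t:focusing}
Let $d \geq 3$ and $\mu = -1$. Then $\mathbf{I}_J(M) \leq C(M_Q - M)^{-\frac12}$ for $0 < M < M_Q$, and
\begin{equation} \label{e:sharp}
\lim_{M \uparrow M_Q} (M_Q - M)^{\frac12}\, \mathbf{I}_J(M) = \frac{\pi}{2}\, \|xQ\|_2\, J(Q).
\end{equation}
The initial data $u_0 = (M/M_Q)^{\frac12}Q$ are asymptotically extremal.
\end{theorem}

For the scattering size, the limit in \eqref{e:sharp} equals $\frac{\pi(d+2)}{4}\|Q\|_2^2\|xQ\|_2$. The corresponding question for the energy-critical wave equation was studied by Duyckaerts and Merle \cite{DuM}, who found logarithmic growth at the threshold.

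Behind both theorems is a monotonicity formula. Write $\langle f,g\rangle = \operatorname{Re}\int f\overline{g}$, and let
\[
\Lambda = x\cdot\nabla + \tfrac d2, \qquad D = -i\Lambda,
\]
so that $D$ is the self-adjoint generator of the dilations $U_sf(x) = e^{ds/2}f(e^sx)$. The classical virial quantity is $\langle Du,u\rangle$. We replace it by
\[
\cA_L(f) = \big\langle L\varphi(D/L)f, f\big\rangle, \qquad \text{where} \quad \varphi(\xi) = \int_0^\xi (1+\eta^8)^{-\frac16}\,\mathrm{d}\eta.
\]
This quantity is invariant under dilations and, since $\varphi$ is bounded,
\begin{equation} \label{e:Abound}
|\cA_L(f)| \leq CL\|f\|_2^2.
\end{equation}
We may allow the coupling constant to depend on time.

\begin{theorem} \label{t:mono}
Let $d \geq 3$, let $\mu : \R \to [0,1]$ be measurable, and let $u$ be a radial solution of \eqref{e:NLS} with mass $M$. If $L \geq C(1+M)^{\frac{2}{d-2}}$, then $t \mapsto \cA_L(u(t))$ is nondecreasing. More precisely, for $t_1 < t_2$ in the lifespan of $u$,
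\[
\cA_L(u(t_2)) - \cA_L(u(t_1)) \geq c\int_{t_1}^{t_2} \Big( \|u\|_q^2 + \big\||x|^{-1}u\big\|_2^2 + \mu(t)\|u\|_p^p \Big)\,\mathrm{d}t.
\]
\end{theorem}

The proof is short and uses neither compactness nor conservation of energy. In particular it gives a direct proof of the theorem of \cite{TVZ}, and it applies to equations which have no conserved energy.

\begin{corollary} \label{c:variable}
If $d \geq 3$ and $\mu : \R \to [0,1]$ is measurable, then every radial $L^2$ solution of \eqref{e:NLS} is global and scatters.
\end{corollary}

Several ingredients have precedents. Bounded observables with positive commutators go back to Putnam, Kato and Lavine \cite{Lavine}. Analytic functions of $D/L$, such as $\tanh(D/L)$, were used by Soffer \cite{Soffer} to prove local decay. Radial symmetry was used to absorb the errors in a truncated virial identity by Ogawa and Tsutsumi \cite{OgT} and, for scattering, by Dodson and Murphy \cite{DM}; a Morawetz estimate truncated in frequency is central to \cite{TVZ}. Our analysis near $Q$ draws on the local virial estimates of Merle and Raphael \cite{MR} and on a Cauchy--Schwarz argument like that of Banica \cite{Banica}. The new point is that, when the truncation is made in the spectrum of $D$, the whole nonlinear error is controlled by the mass and by the linear commutator, with a gain of a power of $L$.

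We stress two limitations. Our upper bounds require radial symmetry and $d \geq 3$, and we do not know the optimal exponent in \eqref{e:poly}.

\textit{Organisation.} Section \ref{section:mono} contains the proofs of Theorem \ref{t:mono}, Corollary \ref{c:variable} and the estimates \eqref{e:poly} and \eqref{e:NLOT}. The upper bounds in Theorem \ref{t:focusing} are proved in Section \ref{section:focusing}. In Section \ref{section:further} we prove the lower bounds in both theorems and explain where the hypotheses are used.

\section{Proof of the monotonicity and the estimates \eqref{e:poly}--\eqref{e:NLOT}} \label{section:mono}

We use the following standard local theory; see \cite{Cazenave, KV}. For $u_0 \in L^2$ there is a unique maximal solution $u \in C(I;L^2) \cap L^p_{\mathrm{loc}}(I;L^p)$, and it preserves mass and radial symmetry. If $\|u\|_{L^p(I\times\R^d)}$ is finite, then $I = \R$ and $u$ scatters. If $u_0 \in H^1$, then $u \in C(I;H^1)$. If a sequence of data converges to $u_0$ in $L^2$, then the solutions converge to $u$ in $C(I';L^2)$ for every compact interval $I' \subset I$. The proofs of these facts rest on Strichartz estimates and apply unchanged to any measurable $\mu : \R \to [-1,1]$. By Fatou's lemma, applied to approximating data of the same mass, it is therefore enough to prove our space-time upper bounds for data in $\Hr$, the space of radial $H^1$ functions.

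Let $F(z) = |z|^{\frac4d}z$ and $\langle\xi\rangle = (1+\xi^2)^{\frac12}$. Implicit constants depend only on $d$. H\"older's and Sobolev's inequalities give
\begin{equation} \label{e:Holder}
\int |f|^{\frac4d}|g||h| \leq \|f\|_2^{\frac4d}\|g\|_q\|h\|_q
\end{equation}
and
\begin{equation} \label{e:HLS}
\|(-\Delta)^{\frac{2-d}{4}}(f\overline{g})\|_2 \lesssim \|f\overline{g}\|_{\frac{d}{d-1}} \leq \|f\|_q\|g\|_2.
\end{equation}

\subsection{Functions of the generator of dilations}
For $f \in \Hr$, regarded as a function of $|x|$, set
\[
w(s) = |\mathbb{S}^{d-1}|^{\frac12}e^{ds/2}f(e^s), \qquad \psi(s) = e^{-s}w(s).
\]
The map $f \mapsto w$ preserves the $L^2$ norm and turns $D$ into $-i\partial_s$. Let $f^\sharp$ be the unitary Fourier transform of $\psi$, and put $\nu = \frac{d-2}{2}$. Changing variables, we find
\begin{equation} \label{e:Mellin}
\big\||x|^{-1}f\big\|_2 = \|f^\sharp\|_2, \qquad \int_{\R^d} \nabla f\cdot\nabla\overline{g} = \int_\R (\xi^2+\nu^2)f^\sharp\overline{g^\sharp}\,\mathrm{d}\xi.
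\end{equation}
Also, $\|f\|_{L^q(\R^d)}$ is a constant multiple of $\|\psi\|_{L^q(\R)}$, so the one-dimensional embedding $H^{1/d}(\R) \subset L^q(\R)$ gives
\begin{equation} \label{e:radialSob}
\|f\|_q \lesssim \|\langle\xi\rangle^{\frac1d}f^\sharp\|_2.
\end{equation}
Since $w$ and $e^{-s}w$ are in $L^2(\R)$, the Fourier transform of $w$ lies in the Hardy space of the strip $-1 < \operatorname{Im}\zeta < 0$, and its boundary value at $\xi - i$ is $f^\sharp(\xi)$. Hence, if $m$ is bounded and holomorphic on $|\operatorname{Im}\zeta| < 2$, then $m(D)$ is bounded on $\Hr$ and
\begin{equation} \label{e:shift}
(m(D)f)^\sharp(\xi) = m(\xi-i)f^\sharp(\xi).
\end{equation}

The functions
\[
\beta(\zeta) = (1+\zeta^8)^{-\frac16}, \qquad \varphi(\zeta) = \int_0^\zeta\beta, \qquad \sigma(\zeta) = \frac{\varphi(\zeta)}{\zeta}
\]
are bounded and holomorphic on $|\operatorname{Im}\zeta| \leq \frac14$, where they satisfy
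\begin{equation} \label{e:symbols}
\begin{gathered}
|\varphi(\zeta)| \lesssim \min(1,|\zeta|), \qquad |1-\beta(\zeta)| + |1-\sigma(\zeta)| \lesssim \min(1,|\zeta|)^8, \\
|\beta'(\zeta)| \lesssim \min(1,|\zeta|)^7\beta(\operatorname{Re}\zeta).
\end{gathered}
\end{equation}
On the real line, $\beta$ and $\sigma$ take values in $(0,1]$. From now on $L \geq L_0$, where $L_0 \geq 8$ is a large constant, and
\[
S = \sigma(D/L), \qquad T = \beta(D/L), \qquad \cA = \cA_L.
\]
The operators $S$ and $T$ are self-adjoint and commute with dilations, and $\Lambda S = iL\varphi(D/L)$ is bounded on $\Hr$. Define
\[
b(\xi) = \operatorname{Re}\Big( iL\varphi\Big(\frac{\xi-i}{L}\Big) \Big) = \operatorname{Re}\int_0^1 \beta\Big(\frac{\xi-i\tau}{L}\Big)\,\mathrm{d}\tau.
\]
By \eqref{e:symbols}, for $\eta \in \R$ and $|y| \leq L^{-1}$ we have
\begin{equation} \label{e:betashift}
|\beta(\eta+iy)-\beta(\eta)| \lesssim L^{-1}\min(1,|\eta|+L^{-1})^7\beta(\eta).
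\end{equation}
Thus $b(\xi)$ is comparable to $\langle\xi/L\rangle^{-4/3}$ if $L_0$ is large. By \eqref{e:Mellin} and \eqref{e:shift},
\begin{equation} \label{e:N}
\cN(f)^2 := \langle\Lambda Sf,-\Delta f\rangle = \int_\R b(\xi)(\xi^2+\nu^2)|f^\sharp(\xi)|^2\,\mathrm{d}\xi,
\end{equation}
so $\cN$ is a norm on $\Hr$.

\begin{lemma} \label{l:norms}
For $f \in \Hr$ and $L \geq L_0$ we have
\begin{align}
\|f\|_q + \big\||x|^{-1}f\big\|_2 &\lesssim \cN(f) \lesssim \|\nabla f\|_2, \label{e:a} \\
\|f-Sf\|_q + \|f-Tf\|_q + L^{-1}\|\Lambda Sf\|_q &\lesssim L^{\frac1d-1}\cN(f), \label{e:b} \\
\|\nabla Tf\|_2^2 + c\,\cN(f-Tf)^2 &\leq (1+CL^{-8})\,\cN(f)^2, \label{e:c} \\
\|Sf\|_2 \leq \|f\|_2, \qquad \|Tf\|_2^2 + \|f-Tf\|_2^2 &\leq \|f\|_2^2. \label{e:d}
\end{align}
If $G$ is a radial Schwartz function, then
\begin{equation} \label{e:e}
\|G-SG\|_{H^1} + \|G-TG\|_{H^1} \leq C_GL^{-8}.
\end{equation}
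\end{lemma}

\begin{proof}
The norm $\cN(f)$ is comparable to $\|Wf^\sharp\|_2$, where $W(\xi) = \langle\xi\rangle\langle\xi/L\rangle^{-2/3}$. Since $\langle\xi\rangle^{1/d} \leq W(\xi) \leq \langle\xi\rangle$, we get \eqref{e:a} from \eqref{e:Mellin} and \eqref{e:radialSob}.

By \eqref{e:shift} and \eqref{e:symbols}, each of $1-S$, $1-T$ and $L^{-1}\Lambda S$ multiplies $f^\sharp$ by a function which is $O(\min(1,\langle\xi\rangle/L))$. Considering the cases $\langle\xi\rangle \leq L$ and $\langle\xi\rangle \geq L$, and using $\frac1d \leq \frac13$, we see that
\[
\min(1,\langle\xi\rangle/L)\,\langle\xi\rangle^{\frac1d} \lesssim L^{\frac1d-1}W(\xi).
\]
So \eqref{e:b} follows from \eqref{e:radialSob}.

For \eqref{e:c}, put $\eta = \xi/L$ and $\zeta = (\xi-i)/L$, and note that $1-\beta(\eta)$ is comparable to $\min(1,|\eta|)^8$. By Young's inequality, for any $\varepsilon > 0$ the right-hand side of \eqref{e:betashift} is at most $\beta(\eta)\big(\varepsilon(1-\beta(\eta)) + C_\varepsilon L^{-8}\big)$. Choosing $\varepsilon$ small gives
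\[
b(\xi) - |\beta(\zeta)|^2 \geq \tfrac12\beta(\eta)(1-\beta(\eta)) - CL^{-8}\beta(\eta).
\]
On the other hand, \eqref{e:symbols} gives $b(\xi)|1-\beta(\zeta)|^2 \lesssim \beta(\eta)(1-\beta(\eta)+L^{-8})$. Integrating these two inequalities against $(\xi^2+\nu^2)|f^\sharp|^2$ proves \eqref{e:c}.

Finally, \eqref{e:d} follows from the spectral theorem, and \eqref{e:e} holds because $|1-\beta(\zeta/L)| + |1-\sigma(\zeta/L)| \lesssim L^{-8}|\zeta|^8$ and $D^kG \in H^1$ for every $k$.
\end{proof}

\subsection{The derivative of $\cA$}
For $f \in \Hr$, let
\[
\cR(f) = \langle\Lambda Sf, F(f)-F(Sf)\rangle.
\]

\begin{lemma} \label{l:virial}
If $u \in C(I;\Hr)$ solves \eqref{e:NLS}, then $\cA(u(t))$ is locally absolutely continuous and
\begin{equation} \label{e:virial}
\frac12\frac{\mathrm{d}}{\mathrm{d}t}\cA(u) = \cN(u)^2 + \mu\Big(\frac2p\|Su\|_p^p + \cR(u)\Big).
\end{equation}
Moreover, for every $f \in \Hr$,
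\begin{equation} \label{e:R}
|\cR(f)| \lesssim M(f)^{\frac2d}L^{\frac2d-1}\cN(f)^2.
\end{equation}
\end{lemma}

\begin{proof}
The operator $L\varphi(D/L) = -i\Lambda S$ is symmetric and bounded on $\Hr$, and $\partial_tu = -i(-\Delta u+\mu F(u))$ is locally bounded in $H^{-1}$. Therefore
\[
\frac12\frac{\mathrm{d}}{\mathrm{d}t}\cA(u) = \langle\Lambda Su,-\Delta u+\mu F(u)\rangle = \cN(u)^2 + \mu\langle\Lambda Su,F(Su)\rangle + \mu\cR(u).
\]
Both $v = Su$ and $\Lambda v$ are in $H^1$. So we may differentiate $\|U_sv\|_p^p = e^{2s}\|v\|_p^p$ at $s = 0$ to get $\langle\Lambda v,F(v)\rangle = \frac2p\|v\|_p^p$. This proves \eqref{e:virial}.

Since $|F(f)-F(Sf)| \lesssim (|f|+|Sf|)^{4/d}|f-Sf|$, we have by \eqref{e:Holder}, \eqref{e:d} and \eqref{e:b} that
\[
|\cR(f)| \lesssim \|f\|_2^{\frac4d}\|f-Sf\|_q\|\Lambda Sf\|_q \lesssim M(f)^{\frac2d}\,L^{\frac1d-1}L^{\frac1d}\,\cN(f)^2. \qedhere
\]
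\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mono}]
If $L \geq C(1+M)^{\frac{2}{d-2}}$ with $C$ large, then $L \geq L_0$ and $M^{\frac2d}L^{\frac2d-1}$ is small enough for \eqref{e:R} to give $|\cR(u)| \leq \frac12\cN(u)^2$. Hence
\[
\frac{\mathrm{d}}{\mathrm{d}t}\cA(u) \geq \cN(u)^2 + \frac4p\,\mu\|Su\|_p^p.
\]
By \eqref{e:Holder} and \eqref{e:b}, $\|u-Su\|_p^p \lesssim M^{\frac2d}L^{\frac2d-2}\cN(u)^2 \lesssim \cN(u)^2$. Together with \eqref{e:a}, this proves the theorem for $H^1$ data. The general case follows by approximation, since $\cA$ is continuous on $L^2$.
\end{proof}

\begin{proof}[Proofs of \eqref{e:poly}, \eqref{e:NLOT} and Corollary \ref{c:variable}]
Take $L = C(1+M)^{\frac{2}{d-2}}$ in Theorem \ref{t:mono} and use \eqref{e:Abound}. For $\mu = 1$ this gives \eqref{e:poly} on the maximal lifespan. For any $\mu : \R \to [0,1]$ it bounds $\|u\|_{L^2_tL^q_x}$, and hence $\|u\|_{L^p_{t,x}}$ by \eqref{e:Holder}, so $u$ is global and scatters. Estimate \eqref{e:NLOT} follows from \eqref{e:poly}, \eqref{e:HLS} and conservation of the mass of $v$.
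\end{proof}

\section{The sharp constant below the ground state} \label{section:focusing}

In this section $\mu = -1$, and we write
\[
E(f) = \frac12\|\nabla f\|_2^2 - \frac1p\|f\|_p^p, \qquad \kappa = \|xQ\|_2.
\]
We recall some classical facts about $Q$ from \cite{W1, W2, Kwong}; see also \cite{CGNT, MR}. The function $Q$ is Schwartz, $E(Q) = 0$, $\|\nabla Q\|_2^2 = \frac d2M_Q$, and the following hold.

\begin{itemize}
\item[(Q1)] For $f \in H^1$, we have $2E(f) \geq \big(1-(M(f)/M_Q)^{2/d}\big)\|\nabla f\|_2^2$.
\item[(Q2)] If $f_n \in \Hr$, $M(f_n) \leq M_Q$, $\|\nabla f_n\|_2 = \|\nabla Q\|_2$ and $E(f_n) \to 0$, then $e^{i\theta_n}f_n \to Q$ in $H^1$ for suitable $\theta_n \in \R$.
\item[(Q3)] Let $\cL_+ = -\Delta+1-(p-1)Q^{p-2}$ and $\cL_- = -\Delta+1-Q^{p-2}$. Then $\cL_- \geq 0$. For real $h \in \Hr$, we have $\langle\cL_+h,h\rangle \geq c\|h\|_{H^1}^2$ if $\langle h,Q\rangle = \langle h,\Lambda Q\rangle = 0$, and $\langle\cL_-h,h\rangle \geq c\|h\|_{H^1}^2$ if $\langle h,Q\rangle = 0$.
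\end{itemize}

A direct calculation gives $\cL_-(|x|^2Q) = -4\Lambda Q$ and $\langle\Lambda Q,|x|^2Q\rangle = -\kappa^2$. The Cauchy--Schwarz inequality for the nonnegative form $\cL_-$ then yields
\begin{equation} \label{e:CS}
\langle\cL_-h,h\rangle \geq \frac{4}{\kappa^2}\langle\Lambda Q,h\rangle^2
\end{equation}
for all real $h \in \Hr$. This inequality is the source of the constant in \eqref{e:sharp}.

Each functional $J$ in \eqref{e:J} depends only on $|f|$ and satisfies $J(U_sf) = e^{2s}J(f)$. By \eqref{e:Holder}, \eqref{e:HLS} and \eqref{e:a}, it has two further properties, uniformly in $L$:
\begin{equation} \label{e:Jprops}
\begin{gathered}
J(f) \lesssim \cN(f)^2 \quad \text{if } M(f) \leq M_Q; \\
J(f) \to J(Q) \quad \text{as } \|f-Q\|_2 + \cN(f-Q) \to 0.
\end{gathered}
\end{equation}

By \eqref{e:virial}, an $\Hr$ solution satisfies $\frac{\mathrm{d}}{\mathrm{d}t}\cA(u) = 2\cV(u)$, where
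\[
\cV(f) = \cN(f)^2 - \frac2p\|Sf\|_p^p - \cR(f).
\]
Suppose that $M(f) = M_Q-\delta$ with $0 < \delta < M_Q$, and write $v = Sf$ and $z = Tf$. Then \eqref{e:c} gives
\begin{equation} \label{e:Vlower}
\cV(f) \geq 2E(z) + c\,\cN(f-z)^2 - CL^{-8}\cN(f)^2 - \cE(f),
\end{equation}
where
\[
\cE(f) = \cR(f) + \frac2p\big(\|v\|_p^p-\|z\|_p^p\big).
\]
By \eqref{e:R}, \eqref{e:Holder} and Lemma \ref{l:norms},
\begin{equation} \label{e:Ecrude}
|\cE(f)| \lesssim L^{\frac2d-1}\cN(f)^2, \qquad \cN(f) \lesssim \|\nabla z\|_2 + \cN(f-z).
\end{equation}

We first deduce a crude bound. Since $M(z) \leq M(f)$, (Q1) gives $E(z) \gtrsim \delta\|\nabla z\|_2^2$, and so $\cV(f) \geq (c\delta-CL^{\frac2d-1})\cN(f)^2$. Taking $L = C\delta^{-\frac{d}{d-2}}$ and using \eqref{e:Abound} and \eqref{e:Jprops}, we obtain
\begin{equation} \label{e:crude}
\mathbf{I}_J(M_Q-\delta) \lesssim \delta^{-\frac{2d-2}{d-2}}.
\end{equation}
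In particular, radial solutions with mass below $M_Q$ are global.

For the sharp bound we choose a much smaller $L$ and compare $\cV$ with $\cA$ itself. For small $\delta > 0$, put
\[
L = \delta^{-\frac{d-2}{2d-2}}, \qquad \ell = \log\frac1\delta, \qquad g_\delta(a) = \delta + \min\Big\{\frac{a^2}{\kappa^2},\frac{|a|}{L\ell}\Big\}.
\]
With this choice,
\begin{equation} \label{e:Lchoice}
L^{-8} \leq \delta^2, \qquad L^{\frac1d-1} = \delta^{\frac12-\frac1d}, \qquad L\ell^2 = o(\delta^{-\frac12}).
\end{equation}

\begin{proposition} \label{p:key}
For every $\varepsilon \in (0,1)$ there is $\delta_0 > 0$ such that
\begin{equation} \label{e:key}
\cV(f) \geq (1-\varepsilon)\,\frac{J(f)}{J(Q)}\,g_\delta(\cA(f))
\end{equation}
whenever $0 < \delta < \delta_0$, $f \in \Hr$ and $M(f) = M_Q-\delta$.
\end{proposition}

\begin{proof}
Suppose that \eqref{e:key} fails for a sequence of pairs $(\delta,f)$ with $\delta \to 0$. We suppress the index, and all limits are taken along this sequence. Both sides of \eqref{e:key} are unchanged by a phase rotation and are multiplied by $e^{2s}$ under $U_s$, so we may apply these symmetries to $f$ freely.

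\emph{Step 1: $f$ is close to $Q$.} By \eqref{e:Abound} we have $g_\delta(\cA(f)) \to 0$, so $\cV(f) \leq o(\cN(f)^2)$. Since $E(z) \geq 0$, it follows from \eqref{e:Vlower} and \eqref{e:Ecrude} that
\[
E(z) + \cN(f-z)^2 = o(\cN(f)^2), \qquad \cN(f) \lesssim \|\nabla z\|_2.
\]
Rescale so that $\|\nabla z\|_2 = \|\nabla Q\|_2$. By (Q2), after a phase rotation $z \to Q$ in $H^1$. Now minimise $\|e^{i\theta}U_sz-Q\|_2$ over $(\theta,s)$. The minimising parameters tend to zero (with $\theta$ taken modulo $2\pi$), and after applying the corresponding symmetry we have
\[
z = Q+h, \qquad h = h_1+ih_2 \to 0 \text{ in } H^1, \qquad \langle h_1,\Lambda Q\rangle = \langle h_2,Q\rangle = 0,
\]
with $h_1$ and $h_2$ real. Define
\[
\delta' = M_Q-M(z), \qquad \rho^2 = \delta' + \|h\|_{H^1}^2 + \cN(f-z)^2.
\]
Then $\rho \to 0$, and $\delta' \geq \delta+\|f-z\|_2^2$ by \eqref{e:d}. Therefore
\begin{equation} \label{e:close}
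\delta \leq \rho^2, \qquad \|f-Q\|_2 + \cN(f-Q) \lesssim \rho.
\end{equation}
In particular $J(f) \to J(Q)$.

\emph{Step 2: $\cE(f) = o(\rho^2)$.} We split $f = Q+(f-Q)$ and apply \eqref{e:e} to the first term and \eqref{e:b} to the second. Using \eqref{e:Lchoice} and \eqref{e:close}, we get
\begin{equation} \label{e:small}
\|f-v\|_q + \|f-z\|_q \lesssim L^{\frac1d-1}\rho \leq \rho^{2-\frac2d}, \qquad \|\Lambda v-\Lambda Q\|_q \lesssim L^{\frac1d}\rho.
\end{equation}
Put $H = |f-Q|+|v-Q|+|z-Q|$ and $K = Q+|f|+|v|+|z|$, so that $\|H\|_q \lesssim \rho$ and $\|K\|_2 \lesssim 1$. If $G$ is a fixed radial Schwartz function, then the self-adjointness of $S$ and $T$, together with \eqref{e:e}, gives
\begin{equation} \label{e:pairing}
|\langle G,f-v\rangle| + |\langle G,f-z\rangle| \leq C_GL^{-8} \leq C_G\,\rho^4.
\end{equation}
We may take $G = F(Q) = Q-\Delta Q$, and also
\[
G = (p-1)Q^{p-2}\Lambda Q = x\cdot\nabla F(Q) + \tfrac d2(p-1)F(Q).
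\]

By the fundamental theorem of calculus, \eqref{e:Holder}, \eqref{e:small} and \eqref{e:pairing},
\[
\|v\|_p^p-\|z\|_p^p = p\langle F(Q),v-z\rangle + O\Big(\int K^{\frac4d}H|v-z|\Big) = O\big(\rho^4+L^{\frac1d-1}\rho^2\big).
\]
Similarly,
\[
\cR(f) = \langle\Lambda Q,F(f)-F(v)\rangle + O\big(L^{\frac2d-1}\rho^2\big).
\]
The real derivative $F'$ is homogeneous of degree $\frac4d$ and smooth away from the origin. As $\frac3d \leq 1$, it follows that $|F'(a)-F'(a')| \lesssim |a-a'|^{\frac3d}(|a|+|a'|)^{\frac1d}$. Hence
\[
\langle\Lambda Q,F(f)-F(v)\rangle = (p-1)\langle Q^{p-2}\Lambda Q,f-v\rangle + O\Big(\int|\Lambda Q|\,H^{\frac3d}K^{\frac1d}|f-v|\Big).
\]
The first term is $O(\rho^4)$ by \eqref{e:pairing}. Since $\frac{3}{dq}+\frac{1}{2d}+\frac1q < 1$ and $\Lambda Q$ is Schwartz, H\"older's inequality and \eqref{e:small} bound the second by
\[
C\|H\|_q^{\frac3d}\|K\|_2^{\frac1d}\|f-v\|_q \lesssim \rho^{2+\frac1d}.
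\]
This completes Step 2.

\emph{Step 3: lower bounds for $\cV(f)$.} The functional $2E+M$ is $C^2$ on $H^1$ and has a critical point at $Q$. Expanding it there gives
\[
2E(z) = \delta' + \langle\cL_+h_1,h_1\rangle + \langle\cL_-h_2,h_2\rangle + o(\rho^2).
\]
We have $2\langle h_1,Q\rangle = -\delta'-\|h\|_2^2 = O(\rho^2)$. Also $\langle Q,\Lambda Q\rangle = 0$, so (Q3) applies to $h_1$ minus its component along $Q$, and gives $\langle\cL_+h_1,h_1\rangle \geq c\|h_1\|_{H^1}^2-O(\rho^3)$. By \eqref{e:Vlower} and Step 2,
\[
\cV(f) \geq \delta' + c\|h_1\|_{H^1}^2 + \langle\cL_-h_2,h_2\rangle + c\,\cN(f-z)^2 - o(\rho^2).
\]
Estimating the third term by (Q3), we find that $\cV(f) \gtrsim \rho^2$, so the error term is $o(\cV(f))$. Estimating the third term by \eqref{e:CS} instead, we conclude that
\begin{equation} \label{e:Vsharp}
\cV(f) \gtrsim \rho^2 \quad \text{and} \quad \cV(f) \geq (1-o(1))\Big(\delta+\frac{y^2}{\kappa^2}\Big), \qquad \text{where } y = 2|\langle\Lambda Q,h_2\rangle|.
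\end{equation}

\emph{Step 4: comparison with $a = \cA(f)$.} Since $\varphi$ is odd and $Q$ is real, $\cA(Q) = 0$. Thus
\[
a = 2\langle-iS\Lambda Q,f-Q\rangle + \cA(f-Q).
\]
The last term is $O(L\rho^2)$ by \eqref{e:Abound} and \eqref{e:close}. In the first term, \eqref{e:e} and \eqref{e:pairing} allow us to drop $S$ and to replace $f-Q$ by $h$, with an error $O(\rho^4)$. Therefore
\[
|a| \leq y+CL\rho^2.
\]
If $L\rho^2 \leq \ell^{-1/2}|a|$, then $y \geq (1-o(1))|a|$, and \eqref{e:Vsharp} gives $\cV(f) \geq (1-o(1))(\delta+a^2/\kappa^2)$. Otherwise $|a|/(L\ell) \leq \ell^{-1/2}\rho^2 = o(\cV(f))$, and \eqref{e:Vsharp} gives $\cV(f) \geq (1-o(1))(\delta+|a|/(L\ell))$. In either case
\[
\cV(f) \geq (1-o(1))\,g_\delta(a).
\]
As $J(f) \to J(Q)$, this contradicts the failure of \eqref{e:key}.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{t:focusing}]
Let $u$ be an $\Hr$ solution of mass $M_Q-\delta$, with $\delta < \delta_0$. By Proposition \ref{p:key},
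\[
J(u(t)) \leq \frac{J(Q)}{2(1-\varepsilon)}\,\frac{1}{g_\delta(\cA(u(t)))}\,\frac{\mathrm{d}}{\mathrm{d}t}\cA(u(t)).
\]
We integrate in time and use \eqref{e:Abound}. Since, by \eqref{e:Lchoice},
\[
\int_{|a| \leq CL}\frac{\mathrm{d}a}{g_\delta(a)} \leq \int_\R\frac{\mathrm{d}a}{\delta+a^2/\kappa^2} + \int_{|a| \leq CL}\frac{\mathrm{d}a}{\delta+|a|/(L\ell)} = \frac{\pi\kappa}{\sqrt\delta} + O(L\ell^2) = \frac{\pi\kappa+o(1)}{\sqrt\delta},
\]
and since $\varepsilon$ is arbitrary, we obtain
\[
\limsup_{\delta \to 0}\sqrt\delta\,\mathbf{I}_J(M_Q-\delta) \leq \frac\pi2\,\kappa\,J(Q).
\]
Together with \eqref{e:crude}, this also gives $\mathbf{I}_J(M_Q-\delta) \lesssim \delta^{-1/2}$ for all $\delta \in (0,M_Q)$.
\end{proof}

\section{Lower bounds and the role of radial symmetry} \label{section:further}

\subsection{Lower bounds}
Let $\mu = \pm1$, let $u_0$ be real, radial and Schwartz, and let
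\[
E_0 = \frac12\|\nabla u_0\|_2^2+\frac\mu p\|u_0\|_p^p
\]
be the conserved energy. The classical virial identity \cite[Section 6.5]{Cazenave} states that
\begin{equation} \label{e:variance}
X(t) := \|xu(t)\|_2^2 = X(0)+8E_0t^2, \qquad \operatorname{Im}\int\overline{u}\,x\cdot\nabla u = 4E_0t.
\end{equation}

\begin{proof}[Proof of the lower bound in Theorem \ref{t:defocusing}]
Let $u_0$ be the positive multiple of $e^{-|x|^2}$ with mass $M \geq 1$. Then $X(0) \lesssim M$ and $E_0 \lesssim M^{1+\frac2d}$, so $X(t) \lesssim M$ for $|t| \leq M^{-\frac1d}$. At such times, half of the mass lies in a ball whose radius depends only on $d$, and H\"older's inequality gives $\|u(t)\|_p^p \gtrsim M^{1+\frac2d}$. Integrating in time completes the proof.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{t:focusing}]
Let $u_0 = \alpha Q$ with $\alpha^2 = 1-\delta/M_Q$. Then $X(0) = \alpha^2\kappa^2$ and
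\[
E_0 = \tfrac12(\alpha^2-\alpha^p)\|\nabla Q\|_2^2 = \tfrac12\delta+O(\delta^2).
\]
Fix $t$ and remove the quadratic phase from $u(t)$ by setting $f = e^{-i\gamma|x|^2}u(t)$, with $\gamma =2E_0t/X(t)$. By \eqref{e:variance},
\[
E(f) = E_0-\frac{8E_0^2t^2}{X(t)} = \frac{E_0X(0)}{\|xf\|_2^2}.
\]
The uncertainty principle gives $\|xf\|_2\|\nabla f\|_2 \geq \frac d2M(f)$, and so $E(f) \lesssim \delta\|\nabla f\|_2^2$ for small $\delta$, uniformly in $t$. By (Q2), a suitable dilation and phase rotation of $f$ tends to $Q$ in $H^1$ as $\delta \to 0$, again uniformly in $t$. The product $J(f)\|xf\|_2^2$ is invariant under these symmetries. Hence the continuity of $J$ and Fatou's lemma give
\[
J(u(t))X(t) = J(f)\|xf\|_2^2 \geq (1-o(1))\,J(Q)\kappa^2
\]
uniformly in $t$. It follows that
\[
\int_\R J(u(t))\,\mathrm{d}t \geq (1-o(1))\,J(Q)\kappa^2\,\frac{\pi}{\sqrt{8E_0X(0)}} = (1-o(1))\,\frac{\pi\kappa J(Q)}{2\sqrt\delta}.
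\]
This completes the proof of \eqref{e:sharp} and shows that these data are asymptotically extremal.
\end{proof}

\subsection{The role of the hypotheses}
The essential use of radial symmetry is in \eqref{e:radialSob}, which controls the $L^q$ norm with $\frac1d$ of a derivative, where a general function needs a whole one. Because $\varphi$ is bounded, the linear commutator \eqref{e:N} can supply only less than half a derivative at high frequencies. The method therefore needs $\frac1d < \frac12$. The same condition appears in the gain $L^{\frac2d-1}$ in \eqref{e:R}, and this is why the case $d = 2$ is excluded.

We leave open whether the scattering size of general defocusing solutions is polynomially bounded in the mass, whether its true growth in the radial case is $M^{\frac{d+1}{d}}$, and whether \eqref{e:sharp} remains valid without symmetry.

\begin{thebibliography}{99}

\bibitem{Banica} V. Banica, \textit{Remarks on the blow-up for the Schr\"odinger equation with critical mass on a plane domain}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{3} (2004), 139--170.

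\bibitem{BBJP} J. Bennett, N. Bez, C. Jeavons, N. Pattakos, \textit{On sharp bilinear Strichartz estimates of Ozawa--Tsutsumi type}, arXiv:1404.2466.

\bibitem{Carneiro} E. Carneiro, \textit{A sharp inequality for the Strichartz norm}, Int. Math. Res. Not. (2009), 3127--3145.

\bibitem{Cazenave} T. Cazenave, \textit{Semilinear Schr\"odinger Equations}, Courant Lecture Notes in Mathematics 10, Amer. Math. Soc., 2003.

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, \textit{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. \textbf{39} (2007/08), 1070--1111.

\bibitem{D1} B. Dodson, \textit{Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d \geq 3$}, J. Amer. Math. Soc. \textbf{25} (2012), 429--463.

\bibitem{D2} B. Dodson, \textit{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. \textbf{285} (2015), 1589--1618.

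\bibitem{DM} B. Dodson, J. Murphy, \textit{A new proof of scattering below the ground state for the 3d radial focusing cubic NLS}, Proc. Amer. Math. Soc. \textbf{145} (2017), 4859--4867.

\bibitem{DuM} T. Duyckaerts, F. Merle, \textit{Scattering norm estimate near the threshold for energy-critical focusing semilinear wave equation}, Indiana Univ. Math. J. \textbf{58} (2009), 1971--2001.

\bibitem{DMR} T. Duyckaerts, F. Merle, S. Roudenko, \textit{Maximizers for the Strichartz norm for small solutions of mass-critical NLS}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{10} (2011), 427--476.

\bibitem{KV} R. Killip, M. Visan, \textit{Nonlinear Schr\"odinger equations at critical regularity}, in Evolution Equations, Clay Math. Proc. 17, Amer. Math. Soc., 2013, 325--437.

\bibitem{KVZ} R. Killip, M. Visan, X. Zhang, \textit{The mass-critical nonlinear Schr\"odinger equation with radial data in dimensions three and higher}, Anal. PDE \textbf{1} (2008), 229--266.

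\bibitem{Kwong} M. K. Kwong, \textit{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. \textbf{105} (1989), 243--266.

\bibitem{Lavine} R. Lavine, \textit{Commutators and scattering theory. I. Repulsive interactions}, Comm. Math. Phys. \textbf{20} (1971), 301--323.

\bibitem{MR} F. Merle, P. Raphael, \textit{The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation}, Ann. of Math. \textbf{161} (2005), 157--222.

\bibitem{OgT} T. Ogawa, Y. Tsutsumi, \textit{Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation}, J. Differential Equations \textbf{92} (1991), 317--330.

\bibitem{OT} T. Ozawa, Y. Tsutsumi, \textit{Space-time estimates for null gauge forms and nonlinear Schr\"odinger equations}, Differential Integral Equations \textbf{11} (1998), 201--222.

\bibitem{PV} F. Planchon, L. Vega, \textit{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 261--290.

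\bibitem{Soffer} A. Soffer, \textit{Monotonic local decay estimates}, arXiv:1110.6549.

\bibitem{Tao} T. Tao, \textit{Global well-posedness and scattering for the higher-dimensional energy-critical nonlinear Schr\"odinger equation for radial data}, New York J. Math. \textbf{11} (2005), 57--80.

\bibitem{TVZ} T. Tao, M. Visan, X. Zhang, \textit{Global well-posedness and scattering for the defocusing mass-critical nonlinear Schr\"odinger equation for radial data in high dimensions}, Duke Math. J. \textbf{140} (2007), 165--202.

\bibitem{W1} M. I. Weinstein, \textit{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. \textbf{87} (1983), 567--576.

\bibitem{W2} M. I. Weinstein, \textit{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. \textbf{16} (1985), 472--491.

\end{thebibliography}

\end{document}
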